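\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Problem}{Problem}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Bs}{\mathcal{B}_1}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bd}[1]{\mathrm{bd}(#1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Ergodic geodesic flow on typical convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the geodesic flow on a typical convex surface in $\R^d$, $d\ge 3$, is ergodic. In fact the geodesic flow and the frame flow are both weakly mixing. Thus almost every geodesic is uniformly distributed, although the curvature vanishes almost everywhere. For the proof we show that these flows depend continuously on the convex body, and we determine their eigenfunctions for a dense set of polytopes.
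\end{abstract}

Through the work of Klee \cite{K}, Zamfirescu \cite{Z0}, Adiprasito \cite{A} and Schneider \cite{S}, the curvature of a typical convex surface is well understood. The surface is $C^1$ and strictly convex, almost all of its points are umbilical of curvature $0$, and almost all of its normal vectors belong to umbilical points of curvature $\infty$. Much less is known about the effect of such a curvature on geodesics. Most points are interior to no geodesic \cite{Z1}, and in $\R^3$ no geodesic is closed \cite{G}. Even the existence of one infinite geodesic was unknown until Kapovitch, Lytchak and Petrunin \cite{KLP} proved that every convex surface carries a measure preserving geodesic flow, defined almost everywhere.

Where do these geodesics go? We show that they go everywhere, and with the right frequency.

\begin{theorem}\label{main}
Let $d\ge 3$. On typical convex surfaces in $\R^d$, the geodesic flow and the frame flow are weakly mixing, and in particular ergodic. Almost every geodesic is dense, and its tangent vectors are uniformly distributed in the unit tangent bundle.
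\end{theorem}

This is an analogue, for convex surfaces, of the theorem of Oxtoby and Ulam \cite{OU} that typical measure preserving homeomorphisms are ergodic. For $d\geq4$, to our knowledge, not one convex surface with ergodic geodesic flow was known. The familiar sources of ergodicity are dispersing and focusing of geodesics. Here both are absent, in the following sense.

\begin{theorem}\label{flat}
On typical convex surfaces in $\R^d$, $d\geq3$, the exponential map at almost every point preserves volume up to the cut locus.
\end{theorem}

Section 1 collects definitions and earlier results. In Section 2 we construct the frame flow of a $C^1$ convex surface and prove that it varies continuously with the surface. Section 3 provides an energy identity and a smoothing procedure on the boundary of a polytope, and Section 4 uses them to determine the eigenfunctions there. Section 5 completes the proofs of both theorems.

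\section{Preliminaries}

Throughout, $n=d-1\ge2$. The set $\B$ of convex bodies in $\R^d$ (compact, convex, with interior points) is a Baire space under the Pompeiu--Hausdorff metric. A property is \emph{typical} if it holds on a residual set. A boundary point $x$ of $K\in\B$ is \emph{smooth} if $K$ has only one outer unit normal $\nu(x)$ there. Let $\Bs$ be the set of \emph{smooth} bodies, those with only smooth boundary points.

\begin{theorem}[Klee \cite{K}]\label{klee}
Typical convex bodies are smooth and strictly convex.
\end{theorem}

In particular, residual subsets of $\Bs$ are residual in $\B$.

The surface $\bd K$ carries its intrinsic metric $\rho$. A \emph{geodesic} is a locally shortest curve of unit speed. Geodesics have one-sided derivatives in $\R^d$ (see Lemma \ref{lib}), and at a smooth point the intrinsic tangent space is identified with the tangent hyperplane by means of these derivatives.

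A \emph{frame} of $K$ is a pair $\omega=(x,E)$, where $x\in\bd K$ is smooth and $E=(e_1,\dots,e_n,\nu(x))\in\SO(d)$. Choosing $x$ according to normalized area, and then $E$ uniformly, defines a probability measure $m_K$ on $\R^d\times\SO(d)$. Its image under $\omega\mapsto(x,e_1)$ is the \emph{Liouville measure}.

\begin{theorem}[Kapovitch, Lytchak, Petrunin {\cite[Theorem 1.1]{KLP}}]\label{klp}
For every $K\in\B$, almost every unit tangent vector of $\bd K$ is the starting direction of a unique geodesic defined on all of $\R$. The resulting geodesic flow is measurable and preserves the Liouville measure.
\end{theorem}

The \emph{geodesic of a frame} is the one starting at $x$ in direction $e_1$. We use the following standard facts, in which $K_j\to K$ in $\B$; see \cite{Sb} for the first two and \cite[Chapter 10]{BBI} for the others.

\begin{itemize}
\item[(F1)] If $x_j\in\bd{K_j}$ and $x_j\to x$, then every limit of outer unit normals of $K_j$ at $x_j$ is an outer normal of $K$ at $x$.
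\item[(F2)] $m_{K_j}\to m_K$ weakly. (This is the weak continuity of support measures.)
\item[(F3)] If $x_j,y_j\in\bd{K_j}$ tend to $x,y$, then $\rho(x_j,y_j)\to\rho(x,y)$. Also $\rho(x,y)\le C_K|x-y|$.
\item[(F4)] $\bd K$ is an Alexandrov space of nonnegative curvature. In particular $\rho(q,\gamma(t))^2-t^2$ is concave in $t$ for every point $q$ and every geodesic $\gamma$.
\end{itemize}

Let $\Phi_t$ be a flow preserving a probability measure. An \emph{eigenfunction} is a nonzero $f\in L^2$ with $f\circ\Phi_t=e^{i\lambda t}f$ for some $\lambda\in\R$ and all $t$. The flow is \emph{weakly mixing} if all eigenfunctions are constant; the case $\lambda=0$ of this condition is \emph{ergodicity}. For real $f\in L^2$ put
\begin{equation}\label{corr}
c(f,t)=\int (f\circ\Phi_t)\,f-\Big(\int f\Big)^2,\qquad w(f,T)=\frac1T\int_0^T c(f,t)^2\,dt .
\end{equation}
By the spectral theorem and Wiener's lemma, $\lim_{T\to\infty}w(f,T)$ exists, and it is zero exactly when $f-\int f$ is orthogonal to all eigenfunctions. So the flow is weakly mixing if and only if this limit vanishes for all $f$, or equivalently for a dense set of $f$.

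\medskip
Ergodicity is hard to obtain in the presence of convexity. Donnay \cite{D} asked in 1988 whether a $C^\infty$ convex surface in $\R^3$ can have ergodic geodesic flow, and the question for positively curved manifolds of any dimension is listed in \cite{BM}. A positively curved two-sphere with this property is constructed in the recent preprint \cite{Ber}. These questions concern the existence of examples. We are concerned with the behaviour of most surfaces:

\begin{Problem}
Is the geodesic flow of Theorem \ref{klp} ergodic on typical convex surfaces?
\end{Problem}

The closest earlier work treats polygons and flat two-dimensional surfaces. Kerckhoff, Masur and Smillie \cite{KMS} proved that the billiard in a typical polygon is ergodic, and Chaika and Forni \cite{CF} that it is weakly mixing. The category argument in Section 5 is of the kind used there. In 2026, ergodicity and weak mixing were obtained for every triangle with an irrational angle \cite{O1,O2}; see also Forni and Moll \cite{FM}. The plan of Sections 3 and 4, which is to expand an eigenfunction in angular Fourier modes and to smooth it along segments avoiding the singularities, is owed to that two-dimensional work. The operators $\eta_\pm$ below go back to Guillemin and Kazhdan \cite{GK}. We carry out the plan on the frame bundle, where it applies in every dimension, and we assume no result of \cite{FM,O1,O2}.

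\section{Geodesics and limits}

The first lemma is classical; we include its short proof.

\begin{lemma}[Liberman \cite{L}]\label{lib}
Let $\gamma$ be a geodesic on $\bd K$ and $u\in\R^d$. If at each point of $\gamma$ there is an outer normal $\nu$ with $\ip u\nu<0$, then $\ip{\gamma(t)}u$ is convex in $t$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be a test function supported in an interval on which $\gamma$ is shortest. For $s>0$ the curve $\gamma-s\varphi u$ avoids the interior of $K$. The nearest point map of $K$ takes it to a curve on $\bd K$ without increasing its length. Hence $\int|\gamma'-s\varphi'u|\ge\int|\gamma'|$ over that interval. Differentiating at $s=0$ gives $-\int\varphi'\ip{\gamma'}u\ge0$.
\end{proof}

A limit of geodesics need not be a geodesic. It is one, however, if some geodesic starts in the limiting direction. The concavity argument below comes from the theory of quasigeodesics \cite{PP}.

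\begin{lemma}\label{geo}
Let $K_j\to K$, and let $\gamma_j$ and $\gamma$ be geodesics on $\bd{K_j}$ and $\bd K$, defined on $[0,\infty)$. Suppose that $x=\gamma(0)$ is smooth, $\gamma_j(0)\to x$ and $\gamma_j'(0)\to v=\gamma'(0)$. Then $\gamma_j\to\gamma$ locally uniformly.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem we may assume that $\gamma_j$ converges to a $1$-Lipschitz curve $\sigma$ on $\bd K$, and we must show $\sigma=\gamma$. Put $\nu=\nu(x)$. By (F1) there is $t_0>0$ such that, for large $j$, all outer unit normals of $K_j$ along $\gamma_j([0,t_0])$ lie within distance $\frac12$ of $\nu$. So Lemma \ref{lib} applies to $u=e-\nu$ for every unit vector $e\perp\nu$, and gives
\[
\ip{\gamma_j(t)-\gamma_j(0)-t\gamma_j'(0)}{e-\nu}\ge0\qquad(0\le t\le t_0).
\]
In the limit, $z(t)=\sigma(t)-x-tv$ satisfies
\[
|\ip{z(t)}e|\le-\ip{z(t)}\nu=\ip{x-\sigma(t)}\nu=o(t),
\]
because $x$ is smooth. Thus $z(t)=o(t)$, and $|\sigma(t)-\gamma(t)|=o(t)$.

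Now suppose that $\gamma$ is shortest on $[a,b]$ and that $|\sigma(t)-\gamma(t)|=o(t-a)$ as $t\downarrow a$. By (F3) and (F4), applied to the $\gamma_j$, the function
\[
\psi(t)=\rho(\gamma(b),\sigma(t))^2-(b-t)^2
\]
is concave. It satisfies $\psi(a)=0$ and $\psi(t)=o(t-a)$. Hence $\psi(b)\le0$, that is, $\sigma(b)=\gamma(b)$.

With $a=0$ this shows that $\sigma=\gamma$ on some interval $[0,c]$, $c>0$. With $a$ slightly below $c$, it shows that no such interval is maximal.
\end{proof}

By (F2) and Skorokhod's representation theorem, Theorem \ref{klp} and Lemma \ref{geo} have the following consequence.

\begin{Cor}\label{couple}
If $K_j\to K$, there are random frames $\omega_j,\omega$ on one probability space, with laws $m_{K_j},m_K$, such that almost surely $\omega_j\to\omega$ and their geodesics satisfy $\gamma_j\to\gamma$ locally uniformly on $[0,\infty)$.
\end{Cor}

We now move frames along geodesics. For a continuous rectifiable curve $\beta:[0,T]\to S^n$, let $\Pi[\beta]\in\SO(d)$ be the rotation which takes $\beta(0)$ to $\beta(T)$ and acts on $\beta(0)^\perp$ as parallel translation along $\beta$ in the unit sphere. If $K$ is smooth, $\gamma$ is the geodesic of $\omega=(x,E)$ and $\nu\circ\gamma$ is locally rectifiable, we put
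\begin{equation}\label{frame}
\Phi_t(\omega)=(\gamma(t),\Pi(t)E),\qquad \Pi(t)=\Pi\big[\nu\circ\gamma|_{[0,t]}\big],
\end{equation}
and likewise for negative $t$. For a $C^\infty$ surface this is the usual \emph{frame flow}: on the surface, as on the sphere, a tangent field is parallel when its derivative is a multiple of $\nu$.

We use \eqref{frame} for polytopes as well. Let $Z$ be the union of the $(n-2)$-faces. Unfolding shows that, at a smooth point, the directions of geodesics which hit $Z$ lie in countably many hyperplanes. Every other geodesic from that point crosses the $(n-1)$-faces transversally at a discrete set of times. We fill each jump of $\nu\circ\gamma$ by the shorter great circle arc. Then $\Pi(t)$ is the parallel translation given by unfolding the facets.

\begin{lemma}\label{transport}
Let smooth bodies $K_j$ converge to $K$. Let geodesics $\gamma_j$ on $\bd{K_j}$ converge uniformly on $[0,T]$ to a geodesic $\gamma$ on $\bd K$, and let the curves $\nu\circ\gamma_j$ have bounded lengths. Suppose that $K$ is smooth, or that $K$ is a polytope and $\gamma$ avoids $Z$ and has smooth endpoints. Then $\Pi[\nu\circ\gamma_j]\to\Pi[\nu\circ\gamma]$.
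\end{lemma}

\begin{proof}
The curve $\nu\circ\gamma$ is rectifiable; for smooth $K$ this follows from (F1) and the lower semicontinuity of length. Let $\ell$ bound all the lengths, and fix $\e>0$.

Let $A\subset S^n$ be a point or a great circle arc of length less than $\pi$. Near $A$ there is a smooth field $s(p)\in\SO(d)$ of frames of the sphere whose covariant derivative vanishes at the points of $A$: translate a frame along a great circle containing $A$, and then along the perpendicular great circles. On some neighbourhood $U_A$ of $A$ the connection form of $s$ has norm at most $\e$. So every curve $\beta$ in $U_A$, from $p$ to $q$, satisfies
\begin{equation}\label{local}
\|\Pi[\beta]-s(q)s(p)^{-1}\|\le\e\cdot\mathrm{length}(\beta).
\end{equation}
In both cases of the lemma there are $0=t_0<\dots<t_N=T$ such that each $\gamma(t_l)$ is smooth and all outer unit normals of $K$ along $\gamma([t_{l-1},t_l])$ lie in a single set $U_{A_l}$. By (F1) the same inclusions hold for $\gamma_j$ when $j$ is large, and $\nu(\gamma_j(t_l))\to\nu(\gamma(t_l))$. Applying \eqref{local} on each interval and multiplying, we find $\limsup_j\|\Pi[\nu\circ\gamma_j]-\Pi[\nu\circ\gamma]\|\le2\e\ell$.
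\end{proof}

Write $\ell_T(\omega)$ for the length of $\nu\circ\gamma|_{[0,T]}$, where $\gamma$ is the geodesic of $\omega$.

\begin{lemma}\label{exist}
There is a continuous function $h$ on $\B$ such that $\int\ell_T\,dm_K\le T\,h(K)$ for all $K\in\Bs$ and $T>0$. For every $K\in\Bs$, formula \eqref{frame} defines almost everywhere a flow which preserves $m_K$ and has the geodesic flow as a factor.
\end{lemma}

\begin{proof}
On a $C^\infty$ convex surface, $|(\nu\circ\gamma)'|$ is at most the sum of the principal curvatures. By invariance of the measure, the inequality holds with $h(K)$ the mean value of this sum. This mean value is a constant multiple of the ratio $V_{d-2}(K)/V_{d-1}(K)$ of intrinsic volumes, and so extends continuously to $\B$.

For $K\in\Bs$, take $C^\infty$ bodies $K_j\to K$ and apply Corollary \ref{couple}. Almost surely $\ell_T(\omega)\le\liminf\ell_T(\omega_j)$, and by Fatou's lemma the right side has expectation at most $Th(K)$. This proves the inequality, and so \eqref{frame} is defined almost everywhere. It is measurable, since \eqref{local} exhibits $\Pi(t)$ as a limit of finite products.

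Moreover, almost surely $\ell_T(\omega_j)$ is bounded along a subsequence. Along it, Lemma \ref{transport} gives $\gamma_j'(t)\to\Pi(t)e_1$ for $0\le t\le T$. Integrating, we see that $\gamma$ is $C^1$ with $\gamma'(t)=\Pi(t)e_1$. Negative times are treated in the same way. Thus $\Phi_t$ is a flow over the geodesic flow. It commutes with the rotations of $(e_2,\dots,e_n)$, so it preserves the uniform measures on the fibres, and hence preserves $m_K$.
\end{proof}

We write $c_K$ and $w_K$ for the quantities \eqref{corr} of the frame flow of $K$.

\begin{theorem}\label{cont}
Let smooth bodies $K_j$ converge to a body $K$ which is smooth or a polytope, and let $f:\R^d\times\SO(d)\to\R$ be bounded and continuous. Then $c_{K_j}(f,t)\to c_K(f,t)$ and $w_{K_j}(f,T)\to w_K(f,T)$ for all $t,T>0$.
\end{theorem}

\begin{proof}
Use Corollary \ref{couple}. Almost surely $\gamma(t)$ is smooth and, in the case of a polytope, $\gamma$ avoids $Z$. By Lemma \ref{transport}, for each $\ell>0$,
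\[
\mathbf 1_{\{\ell_t(\omega_j)\le\ell\}}\cdot|\Phi_t(\omega_j)-\Phi_t(\omega)|\to0\quad\text{almost surely.}
\]
By Lemma \ref{exist}, the probability that $\ell_t(\omega_j)>\ell$ is at most $t\sup_j h(K_j)/\ell$. So $\Phi_t(\omega_j)\to\Phi_t(\omega)$ in probability. Both assertions follow by bounded convergence.
\end{proof}

\section{Some lemmata on polytopes}

In this section and the next we fix a polytope $P\in\B$ and a number $\lambda\in\R$. Constants $C$ depend only on $P$ and $\lambda$.

The set $M=\bd P\setminus Z$ is a connected, oriented, flat Riemannian manifold. Up to a null set, its bundle $\F$ of positive orthonormal frames is the set of frames of $P$. Norms and scalar products of functions refer to the complex space $L^2(\F,m)$, where $m=m_P$. Let $r(\omega)$ be the intrinsic distance from the base point of $\omega$ to $Z$. As $Z$ has codimension two,
\begin{equation}\label{tube}
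m\{r\le\e\}\le C\e^2\qquad(\e>0).
\end{equation}

Over a flat chart $U\subset\R^n$, the bundle $\F$ is $U\times\SO(n)$ with the product measure. Let $X_p$ be the derivative in $x\in U$ in direction $e_p$, the frame being held fixed. The vector fields $X_1,\dots,X_n$ are defined on all of $\F$, commute, and preserve $m$. The frame flow is the flow of $X_1$. All derivatives are taken in the sense of distributions on $\F$. Put
\[
X=X_1,\quad Y=X_2,\quad \eta_\pm=\tfrac12(X\mp iY),\quad L=X-i\lambda=\eta_++\eta_--i\lambda,\quad W=-iY=\eta_+-\eta_-.
\]

Let $\D$ be the space of bounded functions $u$ which vanish where $r$ is small, and for which each derivative $X_{p_1}\cdots X_{p_l}u$ is bounded. No regularity in the frame variable is required. Let $\HH\subset L^2$ be the closure of $\D$ in the Hilbert norm $\|u\|_\HH^2=\|u\|^2+\|Xu\|^2+\|Yu\|^2$. Integration by parts and $XY=YX$ give, first on $\D$ and then on $\HH$,
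\begin{equation}\label{parts}
\ip{\eta_+u}v=-\ip u{\eta_-v},\qquad \|\eta_+u\|^2=\|\eta_-u\|^2=\tfrac14\big(\|Xu\|^2+\|Yu\|^2\big).
\end{equation}

Let $R_\alpha:\F\to\F$ replace $(e_1,e_2)$ by $(e_1\cos\alpha+e_2\sin\alpha,\,-e_1\sin\alpha+e_2\cos\alpha)$. Every $u\in L^2$ is the orthogonal sum of its \emph{modes}
\[
u_k=\frac1{2\pi}\int_0^{2\pi}e^{-ik\alpha}\,u\circ R_\alpha\,d\alpha\qquad(k\in\mathbb Z),
\]
and we write $u_{\ge k}=\sum_{j\ge k}u_j$. Since $R_\alpha$ multiplies $e_1\mp ie_2$ by $e^{\pm i\alpha}$, we have $(\eta_\pm u)_k=\eta_\pm u_{k\mp1}$. The modes of $u\in\D$ lie in $\D$, and $\sum_k\|u_k\|_\HH^2=\|u\|^2_\HH$ by \eqref{parts}.

For $u,v\in L^2$ whose modes all lie in $\HH$, define the symmetric real bilinear forms
\[
J_k(u,v)=\re\Big(\ip{\eta_+u_{k-1}}{\eta_+v_{k-1}}+\ip{\eta_+u_k}{\eta_+v_k}-\frac\lambda2\ip{iu_k}{\eta_+v_{k-1}}-\frac\lambda2\ip{iv_k}{\eta_+u_{k-1}}\Big).
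\]
Completing the square in $\eta_+u_{k-1}$ gives
\begin{equation}\label{lower}
\|\eta_+u_k\|^2\le J_k(u,u)+\frac{\lambda^2}4\|u_k\|^2 .
\end{equation}
For $z\in\D$ and $u\in L^2$ put
\[
B_k(z,u)=\re\big(\ip{\eta_+z}{u_{\ge k+1}}-\ip{\eta_-z}{u_{\ge k-1}}\big).
\]
This expression contains no derivative of $u$.

\begin{lemma}\label{energy}
Let $g\in\D$ and $k\in\mathbb Z$.
\begin{enumerate}
\item[(a)] $J_k(g,g)=\re\sum_{j\ge k}\ip{(Lg)_j}{(Wg)_j}=B_k(Lg,g)$.
\item[(b)] If $f\in L^2$, $Lf=0$, and the modes of $f$ form a bounded subset of $\HH$, then $2J_k(f,g)=B_k(Lg,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ have all its modes in $\HH$. Put $a_j=\|\eta_+u_j\|^2$ and $b_j=\re\ip{iu_j}{\eta_+u_{j-1}}$, so that $J_j(u,u)=a_{j-1}+a_j-\lambda b_j$. By \eqref{parts} we have $\|\eta_-u_{j+1}\|^2=a_{j+1}$ and $\re\ip{iu_j}{\eta_-u_{j+1}}=b_{j+1}$. Hence
\begin{align*}
\re\ip{(Lu)_j}{(Wu)_j}&=\re\ip{\eta_+u_{j-1}+\eta_-u_{j+1}-i\lambda u_j}{\eta_+u_{j-1}-\eta_-u_{j+1}}\\
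&=a_{j-1}-a_{j+1}-\lambda b_j+\lambda b_{j+1}=J_j(u,u)-J_{j+1}(u,u).
\end{align*}
By polarization,
\[
2J_j(u,g)-2J_{j+1}(u,g)=\re\ip{(Lg)_j}{(Wu)_j}+\re\ip{(Lu)_j}{(Wg)_j}.
\]
Take $u=g$ or $u=f$. In both cases the modes of $u$ are bounded in $\HH$, while $\|g_j\|_\HH\to0$. So $J_j(u,g)\to0$ as $j\to\infty$, and we may sum over $j\ge k$. It remains to note that, for $z=Lg\in\D$, \eqref{parts} gives
\[
\ip{z_j}{(Wu)_j}=\ip{(\eta_+z)_{j+1}}{u_{j+1}}-\ip{(\eta_-z)_{j-1}}{u_{j-1}},
\]
so that $\re\sum_{j\ge k}\ip{z_j}{(Wu)_j}=B_k(z,u)$.
\end{proof}

The next lemma supplies the test functions $g$.

\begin{lemma}\label{smooth}
Let $|f|\le1$ and $Lf=0$. For $0<\e\le T$ there is $g=g_{\e,T}\in\D$ with the following properties.
\begin{enumerate}
\item[(i)] $|g|\le1$, $\ |Wg|\le C/\e$, $\ |Lg|\le1/T$ and $|\eta_\pm Lg|\le C/(\e T)$.
\item[(ii)] $Lg=0$ where $r>T+4\e$.
\item[(iii)] $\|g-f\|\le C\sqrt{\e T}+o(1)$ as $\e\to0$, where the term $o(1)$ depends only on $f$ and $\e$.
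\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
\tau(\omega)=\inf\{|t|:r(\Phi_t\omega)\le3\e\},\qquad\chi=\min(1,\tau/T).
\]
These are defined on all of $\F$, since an orbit can end only by running into $Z$. The function $\chi$ is $0$ where $r\le3\e$, is $1$ where $r>T+3\e$, and is Lipschitz with constant $1/T$ along orbits. In a flow box of $X$, the equation $Lf=0$ says that $f$ is $e^{i\lambda t}$ times a function of the transversal coordinates. Therefore $L(\chi f)=fX\chi$. This function is bounded by $1/T$ and vanishes where $r>T+3\e$.

A complete orbit with $\chi(\omega)<1$ spends time at least $2\e$ in $\{r\le4\e\}$ during $[-2T,2T]$. By invariance of $m$ and \eqref{tube},
\begin{equation}\label{bad}
m\{\chi<1\}\le\frac{4T}{2\e}\,m\{r\le4\e\}\le C\e T .
\end{equation}

Fix a smooth radial probability density $\varphi$ supported in the unit ball of $\R^n$. For $y\in\R^n$, let $\omega+y$ be the image of $\omega$ under the time one map of $\sum y_pX_p$. This map is defined at least where $r>|y|$, and it is injective and measure preserving. Put
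\[
S_\e u(\omega)=\int\varphi(y)\,u(\omega+\e y)\,dy\quad\text{if }r(\omega)>\e,\qquad S_\e u(\omega)=0\quad\text{otherwise}.
\]
Then $S_\e$ is a contraction of $L^2$ and of $L^\infty$, and $S_\e u\to u$ in $L^2$, by density of continuous functions of compact support. In flat coordinates, $S_\e$ is ordinary convolution in $x$. So if $u$ is bounded and vanishes where $r\le3\e$, then $S_\e u\in\D$ and $|X_pS_\e u|\le C\e^{-1}\sup|u|$. If $Lu$ is also bounded, then $LS_\e u=S_\e Lu$.

Set $g=S_\e(\chi f)$. Then $Lg=S_\e(fX\chi)$, and (i) and (ii) follow. Finally $\|g-f\|\le\|(1-\chi)f\|+\|S_\e f-f\|$, so (iii) follows from \eqref{bad}.
\end{proof}

\section{Eigenfunctions and cone angles}

We apply Lemma \ref{smooth} twice, first with short segments and then with long ones.

\begin{lemma}\label{bound}
If $|f|\le1$ and $Lf=0$, then $f_k\in\HH$ and $\|f_k\|_\HH\le C$, with $C$ independent of $f$ and $k$.
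\end{lemma}

\begin{proof}
Let $g=g_{\e,\e}$. The set $N=\{r\le5\e\}$ is invariant under all $R_\alpha$, and $Lg$ vanishes outside it. Lemma \ref{energy}(a), Parseval's identity on $N$ and \eqref{tube} give
\[
J_k(g,g)\le\|\mathbf 1_N Lg\|\,\|\mathbf 1_NWg\|\le C\e^{-2}m(N)\le C .
\]
By \eqref{parts} and \eqref{lower}, the modes of $g$ have norm at most $C$ in $\HH$. As $\e\to0$ they converge in $L^2$ to the modes of $f$, and weak compactness of balls in $\HH$ finishes the proof.
\end{proof}

\begin{theorem}\label{parallel}
If $|f|\le1$ and $Lf=0$, then $X_pf=0$ for $p=2,\dots,n$.
\end{theorem}

\begin{proof}
By symmetry it suffices to treat $Y=X_2$. Fix $\delta>0$, and let $g^\e=g_{\e,\delta/\e}$ for $\e^2\le\delta$. By Lemma \ref{smooth},
\[
|Lg^\e|\le\e/\delta,\qquad|\eta_\pm Lg^\e|\le C/\delta .
\]
As $\e\to0$, the functions $\eta_\pm Lg^\e$ tend to $0$ as distributions. Being uniformly bounded, they tend to $0$ weakly in $L^2$. By Lemma \ref{bound}, both parts of Lemma \ref{energy} apply. They give, for each $k$,
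\[
2J_k(f,g^\e)=B_k(Lg^\e,f)\to0,\qquad J_k(g^\e,g^\e)=B_k(Lg^\e,g^\e)\le C/\delta .
\]
By the second relation and \eqref{lower}, the modes of $g^\e$ stay bounded in $\HH$. Along a sequence $\e\to0$, the functions $g^\e$ converge weakly in $L^2$ to some $f^\delta$, and then each mode converges weakly in $\HH$. The first relation yields
\begin{equation}\label{orth}
J_k(f,f^\delta)=0\qquad(k\in\mathbb Z).
\end{equation}

The limit satisfies $|f^\delta|\le1$, $Lf^\delta=0$ and $\|f^\delta-f\|\le C\sqrt\delta$. So Lemma \ref{bound} applies to $f^\delta$, and bounds its modes in $\HH$ \emph{independently of $\delta$}. As $\delta\to0$, they therefore converge weakly in $\HH$ to the modes of $f$, and \eqref{orth} becomes $J_k(f,f)=0$.

Now \eqref{lower} reads $4\|\eta_+f_k\|^2\le\lambda^2\|f_k\|^2$. Summing over $k$, we find that $f\in\HH$ and
\[
\|Xf\|^2+\|Yf\|^2=4\sum_k\|\eta_+f_k\|^2\le\lambda^2\|f\|^2=\|Xf\|^2 .
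\]
Hence $Yf=0$.
\end{proof}

The \emph{cone angle} $\theta_F$ of an $(n-2)$-face $F$ is the sum of the dihedral angles at $F$ of the facets containing $F$. By convexity, $\theta_F<2\pi$.

\begin{theorem}\label{poly}
Suppose that $P$ has a facet $Q$ which is a simplex, and that $\theta_F/\pi$ is irrational for every $(n-2)$-face $F$ of $Q$. Then the frame flow of $P$ is weakly mixing.
\end{theorem}

\begin{proof}
Let $f$ be an eigenfunction with eigenvalue $\lambda$. Since $|f|$ is invariant, $f/(1+|f|)$ is again an eigenfunction, and it is constant only if $f$ is. So we may assume $|f|\le1$. Then $X_1f=i\lambda f$, and $X_pf=0$ for $p\ge2$ by Theorem \ref{parallel}.

Identify $Q$ with a simplex in $\R^n$, and extend this identification to the developing map of the universal cover of $M$. In the resulting coordinates $(x,E)\in\R^n\times\SO(n)$, the function $e^{-i\lambda\ip x{e_1}}f$ is annihilated by all $X_p$. Hence, on the whole cover,
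\[
f(x,E)=e^{i\lambda\ip x{e_1}}\,a(E)\qquad\text{with}\quad 0\ne a\in L^2(\SO(n)).
\]
For a vertex $y$ of $Q$ put $a_y(E)=e^{i\lambda\ip y{e_1}}a(E)$, so that $f=e^{i\lambda\ip{x-y}{e_1}}a_y(E)$.

Let $F$ be an $(n-2)$-face of $Q$ containing $y$. A small loop around $F$ changes the coordinates by $(x,E)\mapsto(y+G(x-y),GE)$, where $G$ is a rotation by $\theta_F$ in the plane normal to $F$. As $f$ is defined on $\F$, it follows that $a_y(GE)=a_y(E)$. The stabilizer of $a_y$ under left translations is a closed subgroup of $\SO(n)$. Since $\theta_F/\pi$ is irrational, it contains all rotations of that plane.

The $n$ facets of the simplex $Q$ through $y$ have linearly independent normals $u_1,\dots,u_n$, and any two of them meet in such a face $F$. So the Lie algebra of the stabilizer contains all bivectors $u_p\wedge u_q$. These form a basis of $\mathfrak{so}(n)$, and thus $a_y$ is a nonzero constant.

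For two distinct vertices $y,y'$, the quotient $a_y/a_{y'}=e^{i\lambda\ip{y-y'}{e_1}}$ is then independent of $e_1$. This forces $\lambda=0$, and $f=a_y$ is constant.
\end{proof}

For example, the regular simplex in $\R^d$ has all cone angles equal to $3\arccos\frac1{d-1}$, so the theorem applies to it whenever $d\ge4$.

\section{Final steps}

\begin{lemma}\label{dense}
The polytopes with weakly mixing frame flow are dense in $\B$.
\end{lemma}

\begin{proof}
Simplicial polytopes are dense. Let $P$ be one, and let $F$ be an $(n-2)$-face of it. For $A$ in the connected group $\mathrm{GL}^+(d)$, let $\theta(A)$ be the cone angle of $AP$ at $AF$. This is a real analytic function of $A$, and $\theta<2\pi$.

Let $u$ be a vector pointing from an interior point of $P$ to a relative interior point $y$ of $F$. It has positive scalar product with the outer normal of each facet containing $F$. Hence the orthogonal projection onto $u^\perp$ maps a neighbourhood of $y$ in $\bd P$ homeomorphically onto an open set. If $A$ tends to this projection, then $\theta(A)\to2\pi$. So $\theta$ is not constant, and $\theta(A)/\pi$ is irrational for almost every $A$.

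As there are finitely many faces, $AP$ satisfies the hypothesis of Theorem \ref{poly} for almost every $A$, and in particular for some $A$ arbitrarily near the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal C$ be a countable, uniformly dense set of real continuous functions of compact support on $\R^d\times\SO(d)$. It is dense in the real space $L^2(m_K)$ for every $K$. For $f\in\mathcal C$ and an integer $k\ge1$ put
\[
\mathcal O(f,k)=\{K\in\Bs:\ w_K(f,T)<1/k\ \text{ for some }T\ge k\}.
\]
By Theorem \ref{cont}, this set is open in $\Bs$. If $P$ is a polytope with weakly mixing frame flow, then $w_P(f,T)<1/k$ for some $T\ge k$. By Theorem \ref{cont} again, all smooth bodies close enough to $P$ lie in $\mathcal O(f,k)$. So $\mathcal O(f,k)$ is dense, by Lemma \ref{dense}.

The intersection of all the sets $\mathcal O(f,k)$ is therefore residual in $\Bs$, and by Theorem \ref{klee} in $\B$. For $K$ in this intersection, $\lim_{T\to\infty}w_K(f,T)=0$ for every $f\in\mathcal C$. So the frame flow of $K$ is weakly mixing, and so is its factor, the geodesic flow. Uniform distribution of almost every orbit follows from Birkhoff's theorem, applied to the functions in $\mathcal C$. Density follows because nonempty open subsets of $\bd K$ have positive area.
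\end{proof}

We turn to Theorem \ref{flat}. For a smooth point $x\in\bd K$ and a unit tangent vector $v$, let $b(x,v)$ be the greatest length of a shortest path starting at $x$ in direction $v$, or $0$ if there is none. The exponential map sends each point $tv$ of
\[
D_x=\{tv:\ 0\le t\le b(x,v)\}
\]
to the point at distance $t$ on this path. The assertion is that $\exp_x$ carries Lebesgue measure on $D_x$ to the area measure of $\bd K$.

\begin{proof}[Proof of Theorem \ref{flat}]
The map $\exp_x:D_x\to\bd K$ is onto, and it is $1$-Lipschitz by Toponogov's comparison (F4). So the preimage of any Borel set has volume at least the area of that set. Passing to complements, we see that $\exp_x$ preserves measure exactly when $\mathrm{vol}(D_x)=\mathrm{area}(\bd K)$. With $\kappa_n$ the volume of the unit $n$-ball, the mean value of the nonnegative difference of these two numbers is
\[
\Delta(K)=\kappa_n\int b(x,e_1)^n\,dm_K-\mathrm{area}(\bd K).
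\]

In Corollary \ref{couple} we have almost surely $\limsup b(\omega_j)\le b(\omega)$, since by (F3) limits of shortest paths are shortest. These numbers are uniformly bounded, so Fatou's lemma shows that $\Delta$ is upper semicontinuous on $\B$.

For a polytope, discard from $D_x$ the null set of points $tv$ for which $t=b(x,v)$ or the geodesic in direction $v$ hits $Z$. On the rest, $\exp_x$ is injective, because shortest paths do not branch, and it is the restriction of a local isometry. So $\Delta$ vanishes on polytopes. The sets $\{\Delta<1/k\}$ are thus open and dense, and $\Delta(K)=0$ for typical $K$.
\end{proof}

Typical convex surfaces are not $C^2$, so Theorem \ref{main} does not decide whether there are $C^\infty$ convex surfaces with ergodic geodesic flow for $d\ge4$. The proof does show that $C^\infty$ convex surfaces of nearly any shape come arbitrarily close to being ergodic.

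\begin{Cor}
Let $f$ be a bounded continuous real function on $\R^d\times\SO(d)$ and let $\e>0$. The bodies $K$ with $C^\infty$ boundary of positive curvature, for which the Birkhoff average $f^*$ along the frame flow satisfies $\|f^*-\int f\,dm_K\|_{L^2(m_K)}<\e$, are dense in $\B$.
\end{Cor}

\begin{proof}
For every $T$, the function $f^*$ is the orthogonal projection of $\frac1T\int_0^Tf\circ\Phi_t\,dt$ onto the invariant functions. So the square of the norm in question is at most $T^{-2}\int_0^T\!\int_0^Tc_K(f,|t-s|)\,ds\,dt$. For a polytope as in Lemma \ref{dense}, this is below $\e^2$ for some $T$. By Theorem \ref{cont}, it remains so for all nearby smooth bodies, and among these are bodies with $C^\infty$ boundary of positive curvature.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} K. Adiprasito; {\it Infinite curvature on typical convex surfaces}, Geom. Dedicata 159, 267--275, 2012.
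\bibitem{Ber} {\it A Bernoulli geodesic flow on a positively curved two-sphere}, preprint, arXiv:2612.22949, 2026.
\bibitem{BBI} D. Burago, Yu. Burago, S. Ivanov; {\it A Course in Metric Geometry}, Amer. Math. Soc., 2001.
\bibitem{BM} K. Burns, V. S. Matveev; {\it Open problems and questions about geodesics}, arXiv:1308.5417.
\bibitem{CF} J. Chaika, G. Forni; {\it Weakly mixing polygonal billiards}, arXiv:2003.00890.
\bibitem{D} V. J. Donnay; {\it Geodesic flow on the two-sphere, Part I: Positive measure entropy}, Ergodic Theory Dynam. Systems 8, 531--553, 1988.
\bibitem{FM} G. Forni, N. Moll; {\it Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128, 2025.
\bibitem{G} P. Gruber; {\it A typical convex surface contains no closed geodesic!}, J. Reine Angew. Math. 416, 195--205, 1991.
\bibitem{GK} V. Guillemin, D. Kazhdan; {\it Some inverse spectral results for negatively curved 2-manifolds}, Topology 19, 301--312, 1980.
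\bibitem{KLP} V. Kapovitch, A. Lytchak, A. Petrunin; {\it Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23, 29--62, 2021.
\bibitem{KMS} S. Kerckhoff, H. Masur, J. Smillie; {\it Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124, 293--311, 1986.
\bibitem{K} V. Klee; {\it Some new results on smoothness and rotundity in normed linear spaces}, Math. Ann. 139, 51--63, 1959.
\bibitem{L} J. Liberman; {\it Geodesic lines on convex surfaces}, Dokl. Akad. Nauk SSSR 32, 310--313, 1941.
\bibitem{O1} OpenAI; {\it Ergodicity of triangular billiards with an irrational angle}, preprint, github.com/openai/math, September 2026.
\bibitem{O2} OpenAI; {\it Weak mixing of triangular billiards with an irrational angle}, preprint, github.com/openai/math, October 2026.
\bibitem{OU} J. C. Oxtoby, S. M. Ulam; {\it Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42, 874--920, 1941.
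\bibitem{PP} G. Perelman, A. Petrunin; {\it Quasigeodesics and gradient curves in Alexandrov spaces}, preprint, 1994.
\bibitem{Sb} R. Schneider; {\it Convex Bodies: The Brunn--Minkowski Theory}, 2nd edition, Cambridge University Press, 2014.
\bibitem{S} R. Schneider; {\it Curvatures of typical convex bodies---the complete picture}, Proc. Amer. Math. Soc. 143, 387--393, 2015.
\bibitem{Z0} T. Zamfirescu; {\it The curvature of most convex surfaces vanishes almost everywhere}, Math. Z. 174, 135--139, 1980.
\bibitem{Z1} T. Zamfirescu; {\it Many endpoints and few interior points of geodesics}, Invent. Math. 69, 253--257, 1982.
\end{thebibliography}
\end{document}
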